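\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Neck pinching for Yamabe maximizing sequences]{Neck pinching for Yamabe maximizing sequences in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed $3$-manifold of positive scalar curvature whose Yamabe constant is within $\e$ of that of the round sphere, we find disjoint stable minimal spheres of area at most $C(\Vol/|\log\e|)^{2/3}$ which cut the manifold into simply connected pieces. The constant is universal and the rate is optimal. A similar statement holds near the Yamabe constant of $\RP^3$. Hence every maximizing sequence of Yamabe metrics on $S^2\times S^1$, $\RP^2\times S^1$, $\RP^3\#\RP^3$ and their connected sums pinches essential spheres or projective planes. We also bound the Yamabe constant sharply in terms of the extremal length of a loop, and determine the case of equality.
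\end{abstract}

\maketitle

\section{Introduction}

The total scalar curvature provides a variational approach to finding the best metric on a manifold. For a closed connected Riemannian $3$-manifold $(M,g)$ with scalar curvature $R$, the Yamabe constant is
\begin{equation}
Y(M,[g])=\inf_{0\neq\varphi\in H^1(M)}\frac{Q_M(\varphi)}{\|\varphi\|_{L^6}^2},\qquad Q_M(\varphi)=\int_M 8|\nabla\varphi|^2+R\varphi^2,
\end{equation}
and the Yamabe invariant is $\sigma(M)=\sup_gY(M,[g])$. By the work of Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}), the infimum is attained. A minimizer $\varphi>0$ gives a metric $\varphi^4g$ of constant scalar curvature, called a Yamabe metric. The round $S^3$ and $\RP^3$ have Yamabe constants
\begin{equation}
Y_1=6(2\pi^2)^{2/3},\qquad Y_2=2^{-2/3}Y_1,
\end{equation}
and $\sigma(M)\le Y_1$ for all $M$.

The supremum is usually not attained. The basic example is the product $S^2\times S^1_\ell$ of the unit sphere and a circle of length $\ell$. Kobayashi \cite{Ko} and Schoen \cite{Sc} showed that its Yamabe constant is
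\begin{equation}\label{Lambda}
\Lambda(\ell)=\min_{0\ne f\in H^1(\R/\ell\Z)}\frac{4\pi\int_0^\ell(8f'^2+2f^2)\,dt}{\big(4\pi\int_0^\ell f^6\,dt\big)^{1/3}}
\end{equation}
and that $\Lambda(\ell)\to Y_1$ as $\ell\to\infty$. In the corresponding Yamabe metrics of unit volume, an essential sphere shrinks to a point. Kobayashi also proved that $\sigma=Y_1$ for every connected sum of $S^2$-bundles over the circle. Using the inverse mean curvature flow, Bray--Neves \cite{BN} proved $\sigma(\RP^3)=Y_2$ (see \cite{MY1} for a proof by harmonic functions). Akutagawa--Neves \cite{AN} then showed that $S^3$ and the sums of sphere bundles are the only $3$-manifolds with $\sigma>Y_2$, and that adding one or more summands $\RP^3$ or $\RP^2\times S^1$ to these gives $\sigma=Y_2$. For other spherical space forms, see the recent preprint \cite{Lo}.

\medskip

These results determine the supremum but do not describe the sequences that approach it. In his program for geometrization, Anderson \cite{An1,An2} proposed to read off the decomposition of $M$ from a maximizing sequence of unit volume Yamabe metrics. The expectation is that, on a reducible manifold, the sequence degenerates along essential spheres as in the example above. He showed in \cite{An2} that degenerations are modelled on static vacuum solutions. In \cite{An3} he located spheres for special sequences when $\sigma(M)\le0$, under additional hypotheses. For $\sigma(M)>0$, Mazurowski--Yao \cite{MY2} proved a stability theorem for almost maximal conformal classes on $S^3$, and left other manifolds aside because of the examples of Kobayashi and Schoen. To our knowledge, it has remained open even on $S^2\times S^1$ whether an arbitrary maximizing sequence must pinch an essential sphere. The available bound $\Area\le 8\pi/\min R$ for stable minimal spheres (see \cite{BBN}) does not tend to zero along such a sequence.

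Our main result answers this question for all the manifolds in \cite{Ko,BN,AN} with infinite fundamental group. The estimate does not depend on the topology.

\begin{thm}\label{main}
Let $(M^3,g)$ be closed and connected with $R>0$. Suppose that
\begin{equation}\label{hyp}
Y(M,[g])^3\ge\frac{Y_k^3}{1+\e}
\end{equation}
for some $k\in\{1,2\}$ and $0<\e\le e^{-3}$. Then there is a finite, possibly empty, union $\cS$ of disjoint, embedded, homotopically non-trivial minimal spheres and projective planes, each of area at most
\begin{equation}\label{areabound}
4\left(\frac{k\Vol(M,g)}{|\log\e|}\right)^{2/3},
\end{equation}
with the following properties.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[\bf (a)] If $k=1$, then $\cS$ consists of stable spheres and every component of $M\setminus\cS$ is simply connected.
\item[\bf (b)] If $k=2$, then $\pi_1(U)$ is finite for every component $U$ of $M\setminus\cS$ such that $\pi_1(U)$ has an element of order two.
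\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $M$ be a connected sum of finitely many copies of $\RP^3$, $\RP^2\times S^1$ and $S^2$-bundles over $S^1$, with $\pi_1(M)$ infinite. Let $g_i$ be unit volume Yamabe metrics with $Y(M,[g_i])\to\sigma(M)$. Then for large $i$ there is a non-empty system $\cS_i$ of disjoint essential minimal spheres and projective planes in $(M,g_i)$ whose largest area tends to zero. It satisfies {\bf (a)} if $\pi_1(M)$ is free and {\bf (b)} otherwise.
\end{cor}

\begin{rem}
The products $S^2\times S^1_\ell$ show that \eqref{areabound} is optimal in {\bf (a)} up to the factor $4$, see Remark \ref{optimal}. We do not know the optimal rate within the smaller class of Yamabe metrics. We also make no claim about convergence of the pieces of $M\setminus\cS_i$.
\end{rem}

The conformal structure degenerates as well, and here we obtain a sharp inequality. For $\gamma\in\pi_1(M)$, let $L_g(\gamma)$ be the least length of a loop freely homotopic to $\gamma$. Define
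\begin{equation}
\ell(\gamma)=\sup_{g'\in[g]}\left(\frac{4\pi L_{g'}(\gamma)^3}{\Vol(M,g')}\right)^{1/2}.
\end{equation}
This is a normalized extremal length. H\"older's inequality on a family of parallel loops shows that it is finite, and that it equals $\ell$ for the generator of $\pi_1(S^2\times S^1_\ell)$.

\begin{thm}\label{length}
Let $(M^3,g)$ be closed and connected, and let $\gamma\in\pi_1(M)$ have infinite order.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[\bf (c)] We have $Y(M,[g])\le\Lambda(\ell(\gamma))$.
\item[\bf (d)] If $\tau\gamma\tau=\gamma^{\pm1}$ for some $\tau\in\pi_1(M)$ of order two, then $Y(M,[g])\le2^{-2/3}\Lambda(\ell(\gamma))$.
\end{enumerate}
The first inequality is rigid:
\begin{enumerate}
\item[\bf (c')] Equality holds in {\bf (c)} if and only if $(M,g)$ is conformal to a product $S^2\times S^1_\ell$ and $\gamma$ generates $\pi_1(M)$.
\end{enumerate}
\end{thm}

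The function $\Lambda$ increases strictly to $Y_1$. So if $Y(M,[g_i])\to Y_1$, then the extremal lengths of all loops of infinite order tend to infinity uniformly, at least as fast as in the model.

\medskip

The proofs rest on the formula of Stern \cite{St}, which combines the Bochner identity with the Gauss--Bonnet theorem on level sets. We apply it to a $3$-harmonic function $s$. The $3$-energy is conformally invariant, and Reznikov \cite{Re} used it to estimate Yamabe constants of homologically atoroidal manifolds. For this exponent, Stern's formula bounds $Q(|\nabla s|^{1/2}f(s))$ by the energy of $f$ on the round cylinder, provided that the level sets of $s$ are connected.

Three difficulties arise. First, $s$ need not be smooth. As in the work of Chan--Chu--Lee--Tsang \cite{CCLT} and Agostiniani--Mantegazza--Mazzieri--Oronzio \cite{AMMO} on $p$-harmonic functions, we argue on the level sets of solutions of a regularized equation and then pass to the limit. Second, level sets in $M$ can be disconnected. We work instead in the cover with fundamental group $\langle\gamma\rangle$, cut along distant minimal spheres on which the solution takes undetermined constant values. Covers and minimal spheres serve a similar purpose in \cite{AN}, and constant boundary values are used to control level sets in \cite{HKK}. Third, the cover may have infinite volume, so small $3$-energy does not give small area. To handle this we push a spherical test function down to $M$, in the spirit of Aubin's covering lemma (see \cite[Section 3]{AN}). Under \eqref{hyp}, its values on different sheets can hardly overlap, and this converts the $L^3$ bound on the cover into an $L^1$ bound.

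Section 2 introduces the minimal spheres and the regularized problem. Section 3 contains the energy inequality. Theorems \ref{main}, \ref{length} and Corollary \ref{cor} are proved in Section 4.

\section{Basic setting}

In Sections 2 and 3, $(M^3,g)$ is closed and connected with $R>0$. We write $X$ for its universal cover, fix $\gamma\in\pi_1(M)$ of infinite order, and put $X_\gamma=X/\langle\gamma\rangle$. Covers carry the lifted metric, and every covering map onto $M$ is denoted by $p$.

By Gromov--Lawson \cite[Theorem 8.1]{GL}, a closed orientable $3$-manifold with $R>0$ has no aspherical prime factor. Its fundamental group is therefore a free product of finite groups and copies of $\Z$. It follows that $\pi_1(M)$ has a free normal subgroup of finite index, whether or not $M$ is orientable.

We begin with two elementary facts.

\begin{lma}\label{push}
Let $p:M'\to M$ be a covering and $\varphi\in H^1(M')$. Then
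\[
\Phi(x)=\Big(\sum_{p(y)=x}\varphi(y)^2\Big)^{1/2}
\]
belongs to $H^1(M)$, and $Y(M,[g])\|\Phi\|_{L^6}^2\le Q_M(\Phi)\le Q_{M'}(\varphi)$.
\end{lma}

\begin{proof}
Apply the Cauchy--Schwarz inequality to the partial sums over an evenly covered set. In the limit, $|\nabla\Phi|^2(x)\le\sum_{p(y)=x}|\nabla\varphi|^2(y)$ almost everywhere. Moreover $\int_MR\Phi^2=\int_{M'}R\varphi^2$.
\end{proof}

\begin{lma}\label{model}
The minimum in \eqref{Lambda} is attained by a smooth, positive, even function $f_\ell$ which is non-increasing on $[0,\ell/2]$ and solves
\begin{equation}\label{ode}
-8f''+2f=6f^5.
\end{equation}
The function $\Lambda$ is strictly increasing.
\end{lma}

\begin{proof}
The first assertion follows from the direct method, symmetric rearrangement and scaling. It gives $\Lambda(\ell)=6(4\pi\int_0^\ell f_\ell^6)^{2/3}$. Let $\ell'<\ell$ and $I=[-\ell'/2,\ell'/2]$. Then
\[
\int_I(8f_\ell'^2+2f_\ell^2)=6\int_If_\ell^6+16(f_\ell f_\ell')(\ell'/2)\le6\int_If_\ell^6.
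\]
Using $f_\ell|_I$ as a test function, we get $\Lambda(\ell')\le6(4\pi\int_If_\ell^6)^{2/3}<\Lambda(\ell)$.
\end{proof}

\subsection{Minimal spheres}
We use the geometric sphere theorem of Meeks--Yau.

\begin{prop}[{\cite[Theorem 7]{MeY}}]\label{MeeksYau}
There are conformal maps $\iota_1,\dots,\iota_r:S^2\to M$ which generate $\pi_2(M)$ as a $\pi_1(M)$-module, such that $\iota_j$ has least area among the maps whose class lies outside the submodule generated by $\iota_1,\dots,\iota_{j-1}$. Each $\iota_j$ is an embedding or a double cover of an embedded projective plane, and the images are disjoint.
\end{prop}

For $a>0$, let $\cS_a$ be the union of the images of those $\iota_j$ with area at most $a$. The areas of the $\iota_j$ are non-decreasing in $j$. Hence any map $S^2\to M$ of area at most $a$ lies in the submodule generated by these $\iota_j$.

An embedded projective plane is $\pi_1$-injective, since $X$ contains no closed non-orientable surface. So the preimage in $X$ of $\bigcup_j\iota_j(S^2)$ is a locally finite union of disjoint minimal spheres, and these generate $H_2(X;\Z)=\pi_2(M)$. We call the closures of the complementary components \emph{chambers}. Since $X$ is simply connected, so is each chamber, and the adjacency graph of the chambers is a tree. There are finitely many chambers modulo $\pi_1(M)$.

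\begin{lma}\label{compact}
Every chamber is compact.
\end{lma}

\begin{proof}
Let $\hat C$ be obtained from a chamber $C$ by capping its boundary spheres with balls. The inclusion $C\to\hat C$ is surjective on $H_2$. It extends to a map $X\to\hat C$ which sends each component of $X\setminus C$ into the corresponding ball, and this map kills the generators of $H_2(X)$. Thus $H_2(\hat C)=0$.

If $C$ were non-compact, then $\hat C$ would be contractible. The stabilizer of $C$ has a free subgroup of finite index, which acts freely, properly and cocompactly on $\hat C$. This is impossible, because a closed aspherical $3$-manifold does not have a free fundamental group.
\end{proof}

Stabilizers of chambers are therefore finite, and $\gamma$ acts on the tree by translation along an axis. Let $D_N$ be the union of the chambers at distance at most $N$ from this axis, and set
\[
\Omega_N=D_N/\langle\gamma\rangle.
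\]
The $\Omega_N$ are compact connected domains which exhaust $X_\gamma$. Their boundaries are unions of minimal spheres, possibly empty. Each component of $X\setminus D_N$ is adjacent to exactly one sphere of $\partial D_N$.

The next lemma reduces Theorem \ref{main} to an $L^1$ estimate.

\begin{lma}\label{cut}
Suppose that $\gamma$ preserves the orientation of $X$, and that some $v\in W^{1,1}_\loc(X)$ satisfies
\[
v\circ\gamma=v+1,\qquad\int_{X_\gamma}|\nabla v|<a.
\]
Then every loop freely homotopic to $\gamma$ meets $\cS_a$.
\end{lma}

\begin{proof}
We proceed in three steps.

\medskip\noindent{\bf Step 1.} Reduction to smooth $v$ with $dv$ compactly supported in $X_\gamma$.
\medskip

Let $C$ be a chamber at distance $N\ge1$ from the axis, and let $v_C$ be the mean of $v$ on $C$. Choose a cutoff $\zeta_C$ which equals $1$ near the boundary sphere facing the axis and $0$ near the other boundary spheres. Replace $v$ by $v_C+\zeta_C(v-v_C)$ on $C$, and by $v_C$ on all chambers behind $C$. We do this $\gamma$-equivariantly for all such $C$.

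Since there are finitely many chambers up to isometry, the Poincar\'e inequality shows that $\int_{X_\gamma}|\nabla v|$ increases by at most a fixed multiple of $\int_{\Omega_N\setminus\Omega_{N-1}}|\nabla v|$. This tends to zero as $N\to\infty$. We fix a large $N$ and mollify. The hypotheses still hold, and $dv$ is now smooth and supported in the interior of $\Omega_{N+1}$.

\medskip\noindent{\bf Step 2.} A sphere of small area.
\medskip

By Sard's theorem and the co-area formula, the map $X_\gamma\to\R/\Z$ induced by $v$ has a regular fibre of area less than $a$. This is a closed oriented surface with intersection number one with $\gamma$. Minimize area in its integral homology class in $\Omega_{N+1}$, using the minimal boundary as a barrier. Each component of the minimizer is either a boundary sphere or a two-sided stable minimal surface. In the latter case it is also a sphere, because $R>0$ (see \cite{SY}). Some component $S$ has non-zero intersection number with $\gamma$, and $\Area(S)<a$.

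\medskip\noindent{\bf Step 3.} Conclusion.
\medskip

A loop freely homotopic to $\gamma$ lifts to a proper $\gamma$-invariant line in $X$. This line has non-zero intersection number with a lift $\tilde S\subset X$ of $S$. Since $\Area(S)<a$, the class of $\tilde S$ in $H_2(X;\Z)$ is an integral combination of components of $p^{-1}(\cS_a)$. So the line meets $p^{-1}(\cS_a)$.
\end{proof}

\subsection{The regularized problem}
Let $\cA_N$ be the set of $u\in W^{1,3}_\loc(X)$ which satisfy $u\circ\gamma=u+1$ and are constant on each component of $X\setminus D_N$. The constants are not prescribed, so $\cA_N\subset\cA_{N+1}$. Choose $\delta_N>0$ with $\delta_N^3\Vol(\Omega_N)\to0$. By the direct method, the functional
\begin{equation}
\int_{\Omega_N}\big(|\nabla u|^2+\delta_N^2\big)^{3/2}
\end{equation}
has a minimizer $u_N\in\cA_N$, which we normalize to have mean zero on a fixed chamber. Write
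\[
w_N=|\nabla u_N|,\qquad\psi_N=(w_N^2+\delta_N^2)^{1/2},\qquad m_N=\int_{\Omega_N}\psi_Nw_N^2>0.
\]
Then
\begin{equation}\label{pde}
\dv(\psi_N\nabla u_N)=0\quad\text{in }D_N,
\end{equation}
and $u_N$ is constant on each boundary sphere. By the $C^{1,\alpha}$ estimates of \cite{To,Li} and Schauder theory, $u_N$ is smooth on $D_N$ up to the boundary. We will not need uniformity of these estimates in $N$.

Suppose that $v\in W^{1,3}_\loc(X)$ is constant on each component of $X\setminus D_N$ and that $v\circ\gamma=v+\kappa$ with $\kappa\in\R$. Then $v-\kappa u_N$ is an admissible variation, and hence
\begin{equation}\label{EL}
\int_{\Omega_N}\psi_N\langle\nabla u_N,\nabla v\rangle=\kappa\,m_N.
\end{equation}
Taking $v=\int_0^{u_N}F$ for a continuous $1$-periodic function $F$, we obtain
\begin{equation}\label{flux}
\int_{\Omega_N}F(u_N)\psi_Nw_N^2=m_N\int_0^1F.
\end{equation}
We also regard $u_N$ as a map $\Omega_N\to\R/\Z$.

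\begin{lma}\label{connected}
If $t\in\R/\Z$ is a regular value of $u_N$ which is not taken on $\partial\Omega_N$, then $\Sigma_t=u_N^{-1}(t)$ is a closed connected surface.
\end{lma}

\begin{proof}
Let $\theta\ge0$ be a smooth function on $\R/\Z$ with integral one, supported very close to $t$. Then $\theta(u_N)du_N=\sum_S\beta_S$, where $S$ runs over the components of $\Sigma_t$ and $\beta_S$ is a closed form supported in a collar of $S$. The period $\kappa_S$ of $\beta_S$ on $\gamma$ is an intersection number, hence an integer, and $\sum_S\kappa_S=1$. Applying \eqref{EL} to a primitive of $\beta_S$ on $X$ gives
\[
\kappa_S\,m_N=\int_{\text{collar of }S}\theta(u_N)\psi_Nw_N^2>0.
\]
Thus $\kappa_S\ge1$ for every $S$, and there is exactly one component.
\end{proof}

\begin{lma}\label{convergence}
The sequence $u_N$ converges in $W^{1,3}_\loc(X)$ to a function $u$ with $u\circ\gamma=u+1$, and $\nabla u_N\to\nabla u$ in $L^3(X_\gamma)$. If $\tau\in\pi_1(M)$ has order two and $\tau\gamma\tau=\gamma^{\pm1}$, then $u\circ\tau=\pm u$ after adding a constant to $u$.
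\end{lma}

\begin{proof}
The closure $\mathcal K$ of $\{dv:v\in\bigcup_N\cA_N\}$ in $L^3(X_\gamma)$ is convex. By uniform convexity it has a unique element of least norm, and every minimizing sequence converges to that element. For $v\in\cA_N$, the minimality of $u_N$ gives
\[
\|\nabla u_N\|_{L^3}\le\|\nabla v\|_{L^3}+\delta_N\Vol(\Omega_N)^{1/3}.
\]
So $du_N$ is a minimizing sequence, and the first assertion follows from the Poincar\'e inequality.

The element $\tau$ preserves the axis of $\gamma$. Hence $v\mapsto\pm v\circ\tau$ preserves each $\cA_N$ and the norm. By uniqueness, $u\circ\tau=\pm u+c$. For the plus sign, $\tau^2=1$ forces $c=0$. For the minus sign, we replace $u$ by $u-c/2$.
\end{proof}

\section{Energy inequality from the regularized equation}

In Sections 3.1 and 3.2 we fix $N$ and drop it from the notation.

\subsection{A pointwise inequality}
On $\{w>0\}$ set $\nu=\nabla u/w$ and $w_\nu=\langle\nabla w,\nu\rangle$. Let $A$, $H=\dv\nu$ and $K$ be the second fundamental form, mean curvature and Gauss curvature of the level sets, and let $\nabla^T$ be the gradient along them. Put
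\[
\eta=\frac{w^2}{w^2+\delta^2}\in[0,1],\qquad c(\eta)=2-\frac{(1-\eta)^2}{2}\in\Big[\frac32,2\Big].
\]
Equation \eqref{pde} says that
\begin{equation}\label{H}
\Delta u=-\eta w_\nu,\qquad wH=\Delta u-w_\nu=-(1+\eta)w_\nu.
\end{equation}
Consider the vector field
\[
Z=\nabla w-(\Delta u)\nu=\nabla w+\eta w_\nu\nu.
\]

\begin{lma}\label{pointwise}
On $\{w>0\}$ we have
\begin{align}
\dv Z&\ge w\Ric(\nu,\nu),\label{rough}\\
2\dv Z&\ge c(\eta)\frac{|\nabla w|^2}{w}+(R-2K)w.\label{fine}
\end{align}
\end{lma}

\begin{proof}
The Bochner formula reads
\[
w\Delta w=|\nabla^2u|^2-|\nabla w|^2+w\langle\nabla\Delta u,\nu\rangle+w^2\Ric(\nu,\nu),
\]
and $|\nabla^2u|^2=w_\nu^2+2|\nabla^Tw|^2+w^2|A|^2$. Since $\dv((\Delta u)\nu)=\langle\nabla\Delta u,\nu\rangle+H\Delta u$, it follows from \eqref{H} that
\begin{equation}\label{divZ}
w\dv Z=|\nabla^Tw|^2+w^2|A|^2-\eta(1+\eta)w_\nu^2+w^2\Ric(\nu,\nu).
\end{equation}
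Because $\eta\le1$, we have
\[
w^2|A|^2\ge\tfrac12w^2H^2=\tfrac12(1+\eta)^2w_\nu^2\ge\eta(1+\eta)w_\nu^2,
\]
which proves \eqref{rough}. Next, insert the Gauss equation $2\Ric(\nu,\nu)=R-2K+H^2-|A|^2$ into \eqref{divZ}:
\begin{align*}
2w\dv Z-(R-2K)w^2&=2|\nabla^Tw|^2+w^2(|A|^2+H^2)-2\eta(1+\eta)w_\nu^2\\
&\ge2|\nabla^Tw|^2+\Big(\tfrac32(1+\eta)^2-2\eta(1+\eta)\Big)w_\nu^2.
\end{align*}
The coefficient of $w_\nu^2$ equals $c(\eta)\le2$, and \eqref{fine} follows.
\end{proof}

\subsection{Integration over the level sets}

\begin{prop}\label{integrated}
The function $h=\sqrt w$ belongs to $H^1(\Omega)$. For every non-negative $F\in C^1(\R/\Z)$,
\begin{equation}\label{regineq}
\int_\Omega F(u)\big(4c(\eta)|\nabla h|^2+Rh^2\big)+4(1+\eta)F'(u)h\langle\nabla h,\nabla u\rangle\le8\pi\int_0^1F.
\end{equation}
\end{prop}

\begin{proof}
Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put $\zeta_j=\zeta(jw)$. The vector field $\zeta_jF(u)Z$ is $C^1$ on $\Omega$. By \eqref{H},
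\[
\langle Z,\nu\rangle=(1+\eta)w_\nu=-wH,\qquad\langle Z,\nabla w\rangle=|\nabla w|^2+\eta w_\nu^2\ge0.
\]
Near a point of $\partial\Omega$ where $w>0$, the boundary is a level set of $u$. It is minimal, so the normal component of $Z$ vanishes there. The divergence theorem now gives
\[
\int_\Omega\zeta_jF(u)\dv Z\le-\int_\Omega\zeta_j(1+\eta)F'(u)\langle\nabla w,\nabla u\rangle.
\]
By \eqref{rough}, $\dv Z$ is bounded below, while the integrand on the right is bounded. By monotone convergence, $F(u)\dv Z$ is integrable on $\{w>0\}$ and
\begin{equation}\label{upper}
\int_{\{w>0\}}F(u)\dv Z\le-\int_\Omega(1+\eta)F'(u)\langle\nabla w,\nabla u\rangle.
\end{equation}

By Sard's theorem, Lemma \ref{connected} and the Gauss--Bonnet theorem, $\int_{\Sigma_t}K\le4\pi$ for almost every $t$. The co-area formula and \eqref{fine} then yield
\begin{equation}\label{lower}
\begin{split}
2\int_{\{w>0\}}F(u)\dv Z&=\int_0^1F(t)\int_{\Sigma_t}\frac{2\dv Z}{w}\,dA\,dt\\
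&\ge\int_{\{w>0\}}F(u)\Big(c(\eta)\frac{|\nabla w|^2}{w}+Rw\Big)-8\pi\int_0^1F.
\end{split}
\end{equation}
Taking $F=1$ in \eqref{upper} and \eqref{lower} shows that $|\nabla w|^2/w$ is integrable on $\{w>0\}$. Since $w$ is Lipschitz, the functions $(w+1/j)^{1/2}$ are bounded in $H^1(\Omega)$, and so $h\in H^1(\Omega)$. For general $F$, the same two inequalities give \eqref{regineq}.
\end{proof}

\subsection{Passage to the limit}
We restore the index $N$. Let $u$ be the limit in Lemma \ref{convergence}, and define
\begin{equation}\label{defs}
m=\int_{X_\gamma}|\nabla u|^3>0,\qquad\ell=\Big(\frac{4\pi}{m}\Big)^{1/2},\qquad s=\ell u,\qquad b=|\nabla s|^{1/2}.
\end{equation}
Then $s\circ\gamma=s+\ell$. The following theorem compares $s$ with the height function on $S^2\times\R$. It is unaffected by adding a constant to $s$.

\begin{thm}\label{energy}
The function $b$ belongs to $H^1(X_\gamma)$, and the following hold.
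\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $\int_XF(s)b^6=4\pi\int_\R F$ for every Borel function $F\ge0$.
\item[(ii)] If $f\in C^1(\R)$ is $\ell$-periodic, then
\[
Q_{X_\gamma}(bf(s))\le4\pi\int_0^\ell(8f'^2+2f^2).
\]
\item[(iii)] If $f\in C^1(\R)$ and $f,f'$ decay exponentially, then $bf(s)\in H^1(X)$ and
\[
Q_X(bf(s))\le4\pi\int_\R(8f'^2+2f^2).
\]
\item[(iv)] $\ell\le\ell(\gamma)$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $h=|\nabla u|^{1/2}$. After passing to a subsequence, $u_N\to u$ and $\nabla u_N\to\nabla u$ almost everywhere. Then $\eta_N\to1$ almost everywhere on $\{h>0\}$. Also $h_N\to h$ in $L^6(X_\gamma)$ and $h_N\nabla u_N\to h\nabla u$ in $L^2(X_\gamma)$.

\medskip\noindent{\bf Step 1.} Proof of (i).
\medskip

We have $0\le\psi_Nw_N^2-w_N^3\le\delta_Nw_N^2$. The integral of the right side tends to zero by H\"older's inequality and the choice of $\delta_N$. So \eqref{flux} becomes $\int_{X_\gamma}F(u)|\nabla u|^3=m\int_0^1F$ in the limit. Equivalently, $u$ pushes the measure $|\nabla u|^3dV$ on $X$ forward to $m\,dt$. Rescaling gives (i).

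\medskip\noindent{\bf Step 2.} The limit of \eqref{regineq}.
\medskip

Let $V_N$ equal $\nabla h_N$ on $\Omega_N$ and zero elsewhere. Taking $F=1$ in \eqref{regineq} gives $\int_{X_\gamma}6|V_N|^2+Rh_N^2\le8\pi$. Since $\min R>0$, we conclude that $h\in H^1(X_\gamma)$ and $V_N\rightharpoonup\nabla h$ in $L^2(X_\gamma)$.

Now let $F\in C^1(\R/\Z)$ be non-negative. The functions $(4c(\eta_N)F(u_N))^{1/2}\mathbf 1_{\{h>0\}}$ are uniformly bounded and converge almost everywhere to $(8F(u))^{1/2}\mathbf 1_{\{h>0\}}$. Since $\nabla h=0$ almost everywhere on $\{h=0\}$, their products with $V_N$ converge weakly to $(8F(u))^{1/2}\nabla h$. Hence
\[
\int_{X_\gamma}8F(u)|\nabla h|^2\le\liminf_{N\to\infty}\int_{\Omega_N}4c(\eta_N)F(u_N)|\nabla h_N|^2.
\]
Fatou's lemma applies to the term containing $R$. The last term on the left of \eqref{regineq} converges, because $(1+\eta_N)F'(u_N)h_N\nabla u_N\to2F'(u)h\nabla u$ strongly in $L^2$. After rescaling, we obtain
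\begin{equation}\label{limit}
\int_{X_\gamma}F(s)\big(8|\nabla b|^2+Rb^2\big)+8F'(s)b\langle\nabla b,\nabla s\rangle\le8\pi\int_0^\ell F
\end{equation}
for every non-negative $\ell$-periodic $F\in C^1(\R)$.

\medskip\noindent{\bf Step 3.} Proof of (ii) and (iii).
\medskip

We have
\[
|\nabla(bf(s))|^2=f(s)^2|\nabla b|^2+(f^2)'(s)\,b\langle\nabla b,\nabla s\rangle+f'(s)^2b^6.
\]
The integral of the last term is given by (i). For the other terms we use \eqref{limit}, with $F=f^2$ in case (ii) and with $F=\sum_{n\in\Z}f(\cdot+n\ell)^2$ in case (iii).

\medskip\noindent{\bf Step 4.} Proof of (iv).
\medskip

Let $m'>m$. Mollifying $u_N$ for large $N$ gives a smooth $v$ with $v\circ\gamma=v+1$, such that $dv$ has compact support in $X_\gamma$ and $\int_{X_\gamma}|\nabla v|^3<m'$. Choose a smooth $\rho>0$ on $M$ with
\[
\rho(x)^3\ge\sum_{y\in X_\gamma,\ p(y)=x}|\nabla v|^3(y),\qquad\int_M\rho^3<m'.
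\]
Every loop freely homotopic to $\gamma$ has a closed lift to $X_\gamma$ on which $dv$ has integral one. Therefore $L_{\rho^2g}(\gamma)\ge1$ and $\ell(\gamma)^2\ge4\pi/m'$. Now let $m'\to m$.
\end{proof}

\section{Proofs of the main results}

We first establish the $L^1$ estimate needed in Lemma \ref{cut}.

\begin{prop}\label{L1}
Assume the hypotheses of Theorem \ref{main}, and let $a$ be the number in \eqref{areabound}. Let $\gamma\in\pi_1(M)$ have infinite order. If $k=2$, assume also that $\tau\gamma\tau=\gamma^{\pm1}$ for some $\tau$ of order two. Then there is $v\in W^{1,1}_\loc(X)$ with $v\circ\gamma=v+1$ and $\int_{X_\gamma}|\nabla v|<a$.
\end{prop}

\begin{proof}
Take $s$ as in \eqref{defs}. Let $G$ be the trivial group if $k=1$, and let $G=\langle\tau\rangle$ if $k=2$. By Lemma \ref{convergence} we may assume that $|s|$ and $|\nabla s|$ are $G$-invariant. For $x\in M$, choose one point $y_i$ from each $G$-orbit in $p^{-1}(x)\subset X$, and put
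\[
\alpha_i=\frac{|\nabla s|(y_i)}{\cosh s(y_i)}.
\]
The sums over $i$ below do not depend on these choices.

\medskip\noindent{\bf Step 1.} The sheets hardly overlap.
\medskip

The function $f=(\cosh t)^{-1/2}$ solves \eqref{ode} and satisfies
\[
4\pi\int_\R f^6=2\pi^2,\qquad4\pi\int_\R(8f'^2+2f^2)=12\pi^2.
\]
Apply Lemma \ref{push} to $\varphi=bf(s)$ on $X$, for which $\Phi^2=k\sum_i\alpha_i$. Together with Theorem \ref{energy} (i) and (iii), this gives
\[
k\int_M\sum_i\alpha_i^3=2\pi^2,\qquad k^3\,Y(M,[g])^3\int_M\Big(\sum_i\alpha_i\Big)^3\le(12\pi^2)^3.
\]
Since $(12\pi^2)^3=2\pi^2k^2Y_k^3$, hypothesis \eqref{hyp} implies
\begin{equation}\label{overlap}
\int_M\Big[\Big(\sum_i\alpha_i\Big)^3-\sum_i\alpha_i^3\Big]\le\frac{2\pi^2\e}{k}.
\end{equation}

\medskip\noindent{\bf Step 2.} The estimate on a long band.
\medskip

Let $T=\frac13|\log\e|\ge1$, so that $\e\cosh^3T\le1$. Put $\beta_i=|\nabla s|(y_i)$ if $|s(y_i)|<T$, and $\beta_i=0$ otherwise. Then $\beta_i\le\alpha_i\cosh T$. The integrand in \eqref{overlap} is a sum of cubic monomials with non-negative coefficients, and hence
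\[
\int_M\Big[\Big(\sum_i\beta_i\Big)^3-\sum_i\beta_i^3\Big]\le\frac{2\pi^2}{k}.
\]
By Theorem \ref{energy} (i), $k\int_M\sum_i\beta_i^3=8\pi T$. H\"older's inequality on $M$ now yields
\begin{align*}
\Big(\frac1{2T}\int_{\{|s|<T\}}|\nabla s|\Big)^3&=\frac{k^3}{8T^3}\Big(\int_M\sum_i\beta_i\Big)^3\le k^2\Vol(M)^2\,\frac{8\pi T+2\pi^2}{8T^3}\\
&\le9\Big(\pi+\frac{\pi^2}{4}\Big)\frac{k^2\Vol(M)^2}{|\log\e|^2}<a^3,
\end{align*}
where we used $9(\pi+\pi^2/4)<64$.

Finally, let $\Xi$ be a primitive of $\frac1{2T}\sum_{n\in\Z}\mathbf 1_{(-T,T)}(\cdot+n\ell)$. It is Lipschitz and $\Xi(t+\ell)=\Xi(t)+1$. So $v=\Xi(s)$ satisfies $v\circ\gamma=v+1$ and
\[
\int_{X_\gamma}|\nabla v|=\frac1{2T}\int_{\{|s|<T\}}|\nabla s|<a.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\cS=\cS_a$, where $a$ is the number in \eqref{areabound}. Let $U$ be a component of $M\setminus\cS$. The components of $X\setminus p^{-1}(\cS)$ are simply connected, so we may regard $\pi_1(U)$ as a subgroup of $\pi_1(M)$.

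We claim that no $\gamma\in\pi_1(U)$ satisfies the assumptions of Proposition \ref{L1}. If $\gamma$ did, then so would $\gamma^2$, which preserves orientation. By Lemma \ref{cut}, every loop representing $\gamma^2$ would meet $\cS$. This contradicts $\gamma^2\in\pi_1(U)$.

\medskip\noindent{\bf Case 1.} $k=1$.
\medskip

By \eqref{hyp}, $\sigma(M)>Y_2$. By \cite{AN}, $M$ is $S^3$ or a connected sum of $S^2$-bundles over $S^1$, so $\pi_1(M)$ is free. The claim says that $\pi_1(U)$ has no element of infinite order, hence it is trivial. Since $\pi_1(M)$ has no torsion, $\cS$ contains no projective plane. Its spheres minimize area in their homotopy classes and are therefore stable. This proves {\bf (a)}.

\medskip\noindent{\bf Case 2.} $k=2$.
\medskip

Suppose that $\pi_1(U)$ is infinite and contains an element $\tau$ of order two. Let $\Gamma$ be a free normal subgroup of finite index in $\pi_1(M)$, and pick $1\ne\xi\in\Gamma\cap\pi_1(U)$. If $\xi$ commutes with $\tau$, take $\gamma=\xi$. Otherwise take $\gamma=\tau\xi\tau\xi^{-1}$, which is a non-trivial element of $\Gamma$ with $\tau\gamma\tau=\gamma^{-1}$. In both cases $\gamma\in\pi_1(U)$ has infinite order and contradicts the claim. This proves {\bf (b)}.
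\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\pi_1(M)$ is free, then $\sigma(M)=Y_1$ by \cite{Ko}. Otherwise $\pi_1(M)$ has an element of order two, and $\sigma(M)=Y_2$ by \cite{AN}. For large $i$, Theorem \ref{main} therefore applies to $g_i$ with $\e=\e_i\to0$. Since $\pi_1(M)$ is infinite, conclusions {\bf (a)} and {\bf (b)} force $\cS_i\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
We may assume that $Y(M,[g])>0$ and, after a conformal change, that $R>0$. Take $s$, $b$ and $\ell$ as in \eqref{defs}. Let $\varphi=bf_\ell(s)$ on $X_\gamma$, and let $\Phi$ be as in Lemma \ref{push}. Clearly $\|\Phi\|_{L^6}\ge\|\varphi\|_{L^6}$. By Theorem \ref{energy} and Lemma \ref{model},
\begin{equation}\label{chain}
\begin{split}
Y(M,[g])\|\varphi\|_{L^6}^2&\le Y(M,[g])\|\Phi\|_{L^6}^2\le Q_M(\Phi)\le Q_{X_\gamma}(\varphi)\\
&\le\Lambda(\ell)\|\varphi\|_{L^6}^2\le\Lambda(\ell(\gamma))\|\varphi\|_{L^6}^2.
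\end{split}
\end{equation}
This is {\bf (c)}.

In the situation of {\bf (d)}, $\tau$ induces a deck transformation of $X_\gamma$ without fixed points. Normalize $s$ so that $s\circ\tau=\pm s$. Since $f_\ell$ is even, $\varphi$ is $\tau$-invariant, and the terms of the sum defining $\Phi^2$ come in equal pairs. Thus $\|\Phi\|_{L^6}^6\ge4\|\varphi\|_{L^6}^6$, and {\bf (d)} follows from the remaining inequalities in \eqref{chain}.
\end{proof}

\begin{proof}[Proof of rigidity in Theorem \ref{length}]
The products give equality by \eqref{Lambda}. Conversely, suppose that equality holds in {\bf (c)}. Then it holds throughout \eqref{chain}, and $\ell=\ell(\gamma)$ by Lemma \ref{model}.

The function $\Phi$ minimizes the Yamabe quotient, so it is smooth and positive. Since $\|\Phi\|_{L^6}=\|\varphi\|_{L^6}$, almost every fibre of $X_\gamma\to M$ contains exactly one point where $\varphi\ne0$. Hence $\varphi/(\Phi\circ p)$ is a function in $H^1_\loc(X_\gamma)$ with values in $\{0,1\}$. As $X_\gamma$ is connected, this function is identically $1$. Therefore $X_\gamma=M$, that is, $\gamma$ generates $\pi_1(M)$.

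It follows that $\Omega_N=M$ for large $N$, and so $s$ is $3$-harmonic. Moreover $|\nabla s|=(\Phi/f_\ell(s))^2$ is bounded away from zero. By \cite{To} and Schauder theory, $s$ is smooth. The submersion $s:M\to\R/\ell\Z$ induces an isomorphism of fundamental groups, so its fibres $\Sigma_t$ are connected.

In the metric $\hat g=b^4g$ we have $|\nabla s|=1$ and $\Delta s=0$. The fibres are thus minimal and equidistant, and they have area $4\pi$ by Theorem \ref{energy} (i). The Riccati and Gauss equations give $\hat R=2\hat K-|\hat A|^2$. By conformal invariance,
\[
Q_M(\varphi)=\int_0^\ell\Big[32\pi f_\ell'^2+\Big(4\pi\chi(\Sigma_t)-\int_{\Sigma_t}|\hat A|^2\Big)f_\ell^2\Big]dt.
\]
Equality in \eqref{chain} forces $\chi(\Sigma_t)=2$ and $\hat A=0$, so $\hat g$ is locally a product. The Euler--Lagrange equation of the minimizer $f_\ell(s)$ is $-8f_\ell''+\hat Rf_\ell=6f_\ell^5$. Comparing with \eqref{ode}, we find $\hat R=2$. Hence $(M,\hat g)$ is the quotient of $S^2\times\R$ by $(x,t)\mapsto(Bx,t+\ell)$ for some $B\in O(3)$.

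Suppose that $Bx_0\ne x_0$ for some $x_0$. A loop in the class $\gamma$ through the image of $(x,t)$ has length at least $(\ell^2+d(x,Bx)^2)^{1/2}$. We can therefore shrink $\hat g$ slightly by a conformal factor near $(x_0,0)$ and keep all loops in this class of length at least $\ell$. The volume then drops below $4\pi\ell$, so $\ell(\gamma)>\ell$. This contradiction shows that $B$ is the identity.
\end{proof}

\begin{rem}\label{optimal}
We check that the rate in Theorem \ref{main} {\bf (a)} is optimal. Below, $c$, $C$ and $t_0$ are positive absolute constants, $c$ and $C$ may change from line to line, and $\ell$ is large.

Since $\Lambda(\ell)\le Y_1$, we have $\int_0^\ell f_\ell^6\le\pi/2$, and so $f_\ell(t)^6\le\pi/(4t)$ on $(0,\ell/2]$. By \eqref{ode}, $f_\ell''\ge f_\ell/8$ on $[t_0,\ell/2]$. As $f_\ell'(\ell/2)=0$, comparison with a hyperbolic cosine gives $f_\ell(\ell/2)\le Ce^{-c\ell}$. Extend $f_\ell-f_\ell(\ell/2)$ by zero outside $[-\ell/2,\ell/2]$ and use it as a test function on $S^2\times\R$, which is conformal to a domain in $S^3$. This shows that $\Lambda(\ell)\ge Y_1-Ce^{-c\ell}$.

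Thus $S^2\times S^1_\ell$ satisfies \eqref{hyp} with $k=1$ and $\e=e^{-c\ell}$. Any system of spheres which cuts it into simply connected pieces contains a non-separating sphere. The area of such a sphere is at least
\[
4\pi=(4\pi c^2)^{1/3}\left(\frac{\Vol(S^2\times S^1_\ell)}{|\log\e|}\right)^{2/3}.
\]
\end{rem}

\end{document}
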